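\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\F{\mathcal F}
\def\A{\mathcal A}
\def\K{\mathcal K}
\def\U{\mathcal U}
\def\I{\mathcal I}
\def\M{\mathcal M}
\def\m{\mathsf m}
\def\k{\mathsf k}
\def\ii{\mathrm i}
\def\tr{\operatorname{tr}}
\def\Tr{\operatorname{Tr}}
\def\e{\varepsilon}

\begin{document}

\title{Strong convergence of SYK matrices to $q$-Gaussian operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that independent Sachdev--Ye--Kitaev matrices converge strongly to $q$-Gaussian operators for every $-1<q<1$, also with mixed interaction orders and with matrix coefficients of doubly exponential size. We determine the strong limit of their joint left and right actions, and we obtain strongly convergent matrix models for the Gaussian operators of type D.
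\end{abstract}

\section{Introduction}

Coxeter groups give rise to noncommutative Gaussian operators. Starting from the symmetric groups, Bo\.zejko and Speicher \cite{BS91,BS94} constructed a Fock representation of the relations
\begin{equation}\label{CCR}
c_ac_b^*-q_{ab}\,c_b^*c_a=\delta_{ab},\qquad a,b=1,\dots,d,
\end{equation}
where $Q=(q_{ab})$ is a real symmetric matrix with entries in $(-1,1)$. The operators $s_a=c_a+c_a^*$ are called mixed $q$-Gaussian, or $q$-Gaussian when all entries equal $q$. Bo\.zejko, Ejsmont and Hasebe carried the construction over to types B and D \cite{BEH15,BEH17}, and asked about the norms of the resulting operators and the algebras they generate. When $q=0$, a principal tool for such questions is random matrix theory. Independent GUE matrices converge to $(s_a)$ in moments \cite{V91}, and they also converge \emph{strongly}, which means that the norm of every noncommutative polynomial converges \cite{HT05}.

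For $q\ne0$, models converging in moments were found by Speicher \cite{Sp92} and \'Sniady \cite{Sn01}. The most studied model today is that of Sachdev, Ye and Kitaev (SYK),
\begin{equation}\label{SYK}
H_a=\binom N{p_a}^{-1/2}\sum_{I\subset\{1,\dots,N\},\ |I|=p_a}g_{a,I}\,\Psi_I,\qquad a=1,\dots,d.
\end{equation}
Here $\Psi_I$ is a selfadjoint product of the Majorana fermions indexed by $I$, and the $g_{a,I}$ are independent standard Gaussian variables. If $p_a/\sqrt N\to\lambda_a\in(0,\infty]$, then the moments converge to those of the mixed $q$-Gaussian operators with
\begin{equation}\label{Q}
q_{ab}=(-1)^{p_ap_b}e^{-2\lambda_a\lambda_b};
\end{equation}
see \cite{FTW19,BINT19,PS22}, and \cite{ES14} for the analogous spin model. Results on norms are recent. Basu, Kothari and Midha \cite{BKM26} found the asymptotic norm of a single matrix of even order $1\ll p\ll\sqrt N$, and He \cite{He26} found the spectral edge of a single matrix also for orders from $\sqrt N$ to $N/2$. For several variables, Caspers and Chen \cite{CC26} constructed strongly convergent models when $|q|<\sqrt2-1$, using tensor products of GUE matrices indexed by a random graph.

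We show that the SYK matrices themselves converge strongly, with no restriction on $q$. Our main result, Theorem \ref{main}, says that
\begin{equation}\label{intro1}
\lim_{N\to\infty}\|P(H_1,\dots,H_d)\|=\|P(s_1,\dots,s_d)\|\qquad\text{almost surely}
\end{equation}
for every polynomial $P$ and all $\lambda_a\in(0,\infty]$. Thus no selfadjoint polynomial in these matrices has outlying eigenvalues. The polynomial may even vary with $N$ and have matrix coefficients of size $\exp(\exp(N^{1/20}))$, while the $H_a$ have size $2^{N/2}$. For even orders the condition $\lambda_a>0$ cannot be dropped, since the limit law is otherwise Gaussian.

Our second result, Theorem \ref{twosided}, concerns the operators $H_a^L,H_a^R$ of left and right multiplication by the \emph{same} matrices. For a common order $p\sim\lambda\sqrt N$ we prove that
\begin{equation}\label{intro2}
\lim_{N\to\infty}\|P(H^L,H^R)\|=\sup_{t}\|P(x^{(t)},y^{(t)})\|\qquad\text{almost surely}.
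\end{equation}
The operators on the right are the left and right $q$-Gaussian operators on a Fock space with one extra particle, which is crossed with weight $t$. The parameter runs over $[0,1]$ for even $p$ and over $[-1,1]$ for odd $p$. These are the chord Hilbert spaces of the physics literature \cite{LS23}, and the theorem shows that they account for the whole spectrum of the two-sided model.

The paper is organized as follows. Section \ref{sec2} compares arbitrary bounded solutions of \eqref{CCR} with the Fock representation. In Section \ref{sec3} we split $H_a$ into a creation and an annihilation part, as in \cite{BKM26} (see also \cite{BKNPW26}). These parts satisfy \eqref{CCR} up to an error. Bounding the error by the number operator gives $O(nN^{-1/2})$ on polynomials of degree $n$ in the $g_{a,I}$, which is not enough, because one needs $n\gg N$. The main new step is a two-sided bound that stays small up to degree $\exp(2N^{1/20})$. It rests on an inequality for products of almost commuting projections. Section \ref{sec4} contains the proofs of \eqref{intro1} and \eqref{intro2}, where we pass from approximate to exact relations by an ultraproduct as in \cite{CC26}. It ends with matrix models for the Gaussian operators of type D.

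\section{Deformed Fock spaces}\label{sec2}

\subsection{Mixed $q$-Fock space}

Inner products are linear in the second variable, and $[n]=\{1,\dots,n\}$. The letter $C$ denotes constants that may change from line to line. For a word $w=w_1\cdots w_n$ in the alphabet $[d]$, let $e_w=e_{w_1}\otimes\cdots\otimes e_{w_n}\in(\C^d)^{\otimes n}$. The empty word gives the vacuum $\Omega$.

Let $Q$ be real and symmetric with $|q_{ab}|\le1$. For $\sigma\in S(n)$, the operator $T_\sigma$ moves the $k$-th letter of $w$ to position $\sigma(k)$ and multiplies by the product of the $q_{w_kw_l}$ over all $k<l$ with $\sigma(k)>\sigma(l)$. The symmetrizer $\mathsf P^{(n)}=\sum_\sigma T_\sigma$ is positive \cite{BS94}. Let $\F_n$ be $(\C^d)^{\otimes n}$ with the form $\langle\cdot,\mathsf P^{(n)}\cdot\rangle$, modulo null vectors, and let $\F=\bigoplus_n\F_n$. The operators
\[
c_a^*e_w=e_{aw},\qquad c_ae_w=\sum_{k=1}^n\delta_{aw_k}\,q_{aw_1}\cdots q_{aw_{k-1}}\,e_{w_1\cdots\check w_k\cdots w_n}
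\]
are mutually adjoint and satisfy \eqref{CCR}. Reversal of words is a unitary on $\F_n$.

Until Section \ref{sec2.3} we assume that $q_*=\max|q_{ab}|<1$. We use three known facts.

\begin{enumerate}[(F1)]
\item \cite{BS94} Each $\mathsf P^{(n)}$ is strictly positive and the $c_a$ are bounded. The vacuum state $\tau$ is a faithful trace on the von Neumann algebra generated by the $s_a=c_a+c_a^*$.
\item \cite{B99,Nou04} The concatenation maps $\m_{j,i}\colon\F_j\otimes\F_i\to\F_{j+i}$ are bounded uniformly in $j,i$, and
\[
\m_{j,i}^*e_w=\sum_{K\subset[j+i],\,|K|=i}\Big(\prod_{k\in K,\ l\notin K,\ k<l}q_{w_kw_l}\Big)\,e_{w|K^c}\otimes e_{w|K}.
\]
\item \cite{B98} The inverses of $\m_{1,n}$ and $\m_{n,1}$ are bounded uniformly in $n$.
\end{enumerate}

The operator $M=\sum_ac_a^*c_a$ equals $\m_{1,n}\m_{1,n}^*$ on $\F_{n+1}$. By (F3) there is $\omega>0$ such that $M\ge\omega$ on $\Omega^\perp$. The vector $s_{w_1}\cdots s_{w_n}\Omega$ is $e_w$ plus shorter words. Hence $\Omega$ is cyclic for the C$^*$-algebra $\A_Q$ generated by the $s_a$, and the monomials in the $s_a$ are linearly independent. We write $\A_q$ when all entries of $Q$ equal $q$.

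\subsection{Comparison with the Fock representation}

Let $A_1,\dots,A_d$ be bounded operators on a Hilbert space $\K$ which satisfy \eqref{CCR}. Define
\[
C_n\colon\F_n\otimes\K\to\K,\qquad C_n(e_w\otimes\xi)=A_{w_1}^*\cdots A_{w_n}^*\xi.
\]

\begin{lemma}\label{rows}
We have $\sup_n\|C_n\|<\infty$.
\end{lemma}

\begin{proof}
Let $D_a$ be the diagonal matrix with entries $q_{a1},\dots,q_{ad}$. Its $n$-th tensor power commutes with $\mathsf P^{(n)}$, so it has norm at most $q_*^n$ on $\F_n$. The definition of $C_n$ and \eqref{CCR} give
\[
(c_a\otimes1)C_{n+1}^*=C_n^*A_a,\qquad A_aC_{n+1}=C_n(c_a\otimes1)+C_{n+1}(D_a^{\otimes(n+1)}\otimes A_a).
\]
Therefore
\[
(M\otimes1)\,C_{n+1}^*C_{n+1}=\sum_a(c_a^*\otimes1)\,C_n^*C_n\,(c_a\otimes1)+E_n,\qquad\|E_n\|\le Cq_*^{n+1}\|C_n\|\|C_{n+1}\|.
\]
Test this identity on approximate eigenvectors of $C_{n+1}^*C_{n+1}$ for the top of its spectrum. Since $M\ge\omega$, we get $\|C_{n+1}\|^2\le\|C_n\|^2+\|E_n\|/\omega$. Hence $\|C_{n+1}\|\le(1+Cq_*^{n+1})\|C_n\|$, and the product of these factors converges.
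\end{proof}

The next proposition is the comparison we need. For scalar coefficients and $q_{ab}=q$ with $|q|<\sqrt2-1$ it follows from \cite{JSW94}. The proof uses a Haagerup type inequality in the manner of \cite{B99,Nou04}, and removes its polynomial factor by taking powers, as in \cite{Bra14,Mi23}.

\begin{proposition}\label{compare}
Let $\mathcal C\subset\mathbb B(\K)$ be a unital C$^*$-algebra commuting with the $A_a$. For every $*$-polynomial $P$ with coefficients in $\mathcal C$,
\[
\|P(A_1,\dots,A_d)\|\le\|P(c_1,\dots,c_d)\|_{\mathcal C\otimes_{\min}\mathbb B(\F)}.
\]
\end{proposition}

\begin{proof}
Let $n$ be the degree of $P$. Moving all creation operators to the left by \eqref{CCR}, we get
\[
P(A)=\sum_{j+l\le n}C_j\,z_{j,l}\,C_l^*,\qquad z_{j,l}\in\mathbb B(\F_l,\F_j)\otimes\mathcal C.
\]
The same $z_{j,l}$ represent $P(c)$. In the Fock representation the restriction of $C_j$ to $\F_j\otimes\F_i$ is $\m_{j,i}$. So the block of $P(c)$ from $\F_l$ to $\F_j$ is
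\begin{equation}\label{blocks}
P_{j,l}=\sum_{i=0}^{\min(j,l)}\m_{j-i,i}\,(z_{j-i,l-i}\otimes1_{\F_i})\,\m_{l-i,i}^*.
\end{equation}

We invert this formula. Let $W_i$ be the operator $T_\sigma$ on $\F_i$ for the order-reversing permutation. It is a contraction, being the product of the reversal and a diagonal contraction commuting with $\mathsf P^{(i)}$. For $r\ge1$ we have the antipode identity
\begin{equation}\label{antipode}
\sum_{i=0}^r(-1)^i\,\m_{r-i,i}\,(1\otimes W_i)\,\m_{r-i,i}^*=0.
\end{equation}
Indeed, by (F2) the left side equals $\sum_{K\subset[r]}(-1)^{|K|}T_{\sigma_K}$, where $\sigma_K$ lists the positions in $K^c$ in increasing order and then those in $K$ in decreasing order. Adding $r$ to $K$ or removing it does not change $\sigma_K$, so the terms cancel in pairs. From \eqref{blocks}, \eqref{antipode} and the associativity of concatenation,
\[
z_{j,l}=\sum_{i=0}^{\min(j,l)}(-1)^i\,\m_{j-i,i}\,(P_{j-i,l-i}\otimes W_i)\,\m_{l-i,i}^*.
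\]
By (F2), $\|z_{j,l}\|\le C(n+1)\|P(c)\|$. Lemma \ref{rows} then gives $\|P(A)\|\le C(n+1)^3\|P(c)\|$, with $C$ independent of $P$. Apply this to $(P^*P)^k$, take the $2k$-th root and let $k\to\infty$.
\end{proof}

\subsection{Two-sided Fock spaces}\label{sec2.3}

Suppose that $q_{ab}=q$ for $a,b\in[d]$, where $0<|q|<1$. For $t\in[-1,1]$, add a letter $0$ with $q_{0a}=t$ and $q_{00}=0$. Let $\F^{(t)}$ be the closed span, in the enlarged Fock space, of the words containing $0$ exactly once, and let $\Omega_t=e_0$. For $a\in[d]$, let $l_a^*$ and $r_a^*$ attach the letter $a$ on the left and on the right. Let $S$ multiply a word with $n$ nonzero letters by $tq^n$. Then $S=S^*$, and the formula for the annihilation operators gives
\begin{equation}\label{chord}
\begin{aligned}
l_al_b^*&=\delta_{ab}+q\,l_b^*l_a,\qquad& l_ar_b^*&=\delta_{ab}S+r_b^*l_a,\qquad& l_aS&=q\,Sl_a,\\
r_ar_b^*&=\delta_{ab}+q\,r_b^*r_a,& l_ar_b&=r_bl_a,& r_aS&=q\,Sr_a.
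\end{aligned}
\end{equation}
These are the chord relations of \cite{LS23}. The first column shows, by induction on the length of words, that $l_a$ and $r_a$ have norm at most $(1-|q|)^{-1/2}$. We put
\[
x_a^{(t)}=l_a+l_a^*,\qquad y_a^{(t)}=r_a+r_a^*,\qquad S^{(t)}=S\qquad\text{on }\F^{(t)}.
\]
As before, $\Omega_t$ is cyclic for the $x_a^{(t)}$ and $y_a^{(t)}$.

By \eqref{chord}, any $*$-polynomial $P$ in $l_a,r_a,S$ is a combination of monomials in which the creation operators come first, then a power of $S$, and then the annihilation operators. The monomials containing only $S$ form a polynomial $f_P(S)$. In any representation of \eqref{chord}, call $v$ a \emph{vacuum vector} if $l_av=r_av=0$ for all $a$. Then
\begin{equation}\label{vac}
\langle v,Pv'\rangle=\langle v,f_P(S)v'\rangle\qquad\text{for vacuum vectors }v,v'.
\end{equation}
In particular, a representation with a cyclic vacuum vector on which $S=t$ is equivalent to $\F^{(t)}$. Thus $\F^{(0)}=\F\otimes\F$, while $\F^{(1)}$ is $\F$ with its left and right annihilation operators.

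\begin{proposition}\label{compare2}
Let $\Sigma\subset[-1,1]$ be a closed set containing $0$. Suppose that bounded operators on $\K$ satisfy \eqref{chord}, and that $S$ is selfadjoint with spectrum in $\Sigma$. Then every $*$-polynomial $P$ in these operators satisfies
\[
\|P\|\le\sup_{t\in\Sigma}\|P\|_{\mathbb B(\F^{(t)})}.
\]
\end{proposition}

\begin{proof}
Denote the right side by $\beta$. Since $q\neq0$, the kernel of $S$ reduces all the operators. On this kernel the $l_a$ commute with the $r_b$ and $r_b^*$. Two applications of Proposition \ref{compare} bound the norm of $P$ there by its norm on $\F\otimes\F=\F^{(0)}$.

We may therefore assume that $S$ is injective. Let $\xi$ lie in the spectral subspace $\{|S|\ge\e\}$, and let $Y$ be a product of $n$ annihilation operators with $|q|^n<\e$. Then
\[
\|Y\xi\|=|q|^{nk}\|S^kYS^{-k}\xi\|\le(|q|^n/\e)^k\|Y\|\|\xi\|\qquad\text{for all }k,
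\]
so $Y\xi=0$. It follows that every nonzero reducing subspace contains a nonzero vacuum vector. Consider the finite sums $\xi=\sum_iY_i^*v_i$, where the $Y_i$ are products of annihilation operators and the $v_i$ are vacuum vectors. Their closure is reducing and contains all vacuum vectors, so they are dense. By \eqref{vac},
\[
\langle\xi,(\beta^2-P^*P)\xi\rangle=\sum_{i,j}\langle v_i,f_{ij}(S)v_j\rangle,\qquad f_{ij}(t)=\langle Y_i^*\Omega_t,(\beta^2-P^*P)Y_j^*\Omega_t\rangle.
\]
The matrix $(f_{ij}(t))$ is positive for every $t\in\Sigma$. By the spectral theorem the sum is nonnegative.
\end{proof}

\section{Creation and annihilation operators of the SYK model}\label{sec3}

\subsection{SYK matrices}

Let $N$ be even. Let $\psi_1,\dots,\psi_N$ be anticommuting selfadjoint unitaries generating the algebra $\M_N$ of matrices of size $2^{N/2}$, and let $\tr$ be its normalized trace. For $I=\{i_1<\dots<i_p\}$ put $\Psi_I=\ii^{p(p-1)/2}\psi_{i_1}\cdots\psi_{i_p}$. These matrices are selfadjoint unitaries, they form an orthonormal basis of $L^2(\M_N,\tr)$, and
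\begin{equation}\label{signs}
\Psi_I\Psi_J=\e(I,J)\Psi_J\Psi_I,\qquad\e(I,J)=(-1)^{|I||J|+|I\cap J|}.
\end{equation}

From now on we assume that, for each $a\in[d]$, the order $p_a=p_a(N)\le N/2$ has constant parity and $p_a/\sqrt N\to\lambda_a\in(0,\infty]$. We define $H_a$ by \eqref{SYK} and $Q$ by \eqref{Q}, with $e^{-\infty}=0$. Every $q\in(-1,1)$ is obtained from a common order $p_a=p$. Let $\I_a$ be the family of $p_a$-element subsets of $[N]$ and let $m_a=|\I_a|$. Estimates are understood to hold for all large $N$.

In the rest of this section the $\Psi_I$ may be any selfadjoint unitaries on a Hilbert space $\mathcal H$ which satisfy \eqref{signs}. Our bounds do not depend on this choice. Let $\mathcal G$ be the space of polynomials in the $g_{a,I}$ with the Gaussian inner product. The derivative $\partial_{a,I}$ has the adjoint $g_{a,I}-\partial_{a,I}$. On $\mathcal G\otimes\mathcal H$ define
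\[
b_{a,I}=\partial_{a,I}\otimes\Psi_I,\qquad A_a=m_a^{-1/2}\sum_{I\in\I_a}b_{a,I}.
\]
Multiplication by $H_a$ is then $A_a+A_a^*$. We write $\|T\|_n$ for the norm of $T$ on the vectors of degree at most $n$. We also need the column operator
\[
B_a\xi=\sum_{I\in\I_a}e_I\otimes b_{a,I}\xi\ \in\ \ell^2(2^{[N]})\otimes\mathcal G\otimes\mathcal H.
\]
Since $B_a^*B_a$ is the number operator of the variables $g_{a,I}$, we have $\|B_a\|_n^2\le n$. Operators on $\ell^2(2^{[N]})$ will act on the first tensor factor.

By \eqref{signs}, $b_{a,I}b_{b,J}^*=\delta_{ab}\delta_{IJ}+\e(I,J)b_{b,J}^*b_{a,I}$. Hence, for every real $x$,
\begin{equation}\label{defect}
A_aA_b^*-\delta_{ab}-xA_b^*A_a=B_b^*\Delta_xB_a,\qquad\Delta_x(J,I)=\frac{\e(I,J)-x}{\sqrt{m_am_b}},
\end{equation}
where the kernel $\Delta_x=\Delta_x^{ab}$ is zero outside $\I_b\times\I_a$.

\subsection{Products of almost commuting projections}

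Let $\sigma^x,\sigma^y,\sigma^z$ be the Pauli matrices. Fix an angle $\varphi$ and put
\[
\Pi=\tfrac12(1+\cos\varphi\,\sigma^z+\sin\varphi\,\sigma^x),\qquad\kappa=\tfrac12\sin^2\varphi.
\]
On $(\C^2)^{\otimes n}$ consider the projections
\[
\Pi_i=\tfrac12\big(1+\cos\varphi\,\sigma_i^z+\sin\varphi\,\sigma_1^z\cdots\sigma_{i-1}^z\sigma_i^x\big),\qquad i\in[n].
\]
Without the string of $\sigma^z$ they would have a common fixed vector. With it, a product of these projections loses an amount of order $\kappa^2$ for each \emph{pair} of indices.

\begin{lemma}\label{projections}
Suppose that $k^3\kappa\le1/12$. A product of at most $k$ of the $\Pi_i$, in which exactly $j$ different indices occur, has norm at most $1-\kappa^2j(j-1)/12$.
\end{lemma}

\begin{proof}
The operators
\[
\gamma_i=\sigma_1^z\cdots\sigma_{i-1}^z\sigma_i^x,\qquad\gamma_i'=\sigma_1^z\cdots\sigma_{i-1}^z\sigma_i^y,\qquad\gamma_0=\sigma_1^z\cdots\sigma_n^z
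\]
are anticommuting selfadjoint unitaries, and $\sigma_i^z=-\ii\gamma_i\gamma_i'$. Conjugation by $(1+\ii\gamma_0)/\sqrt2$ fixes $\sigma_i^z$ and sends $\gamma_i$ to $-\ii\gamma_i\gamma_0$. After this conjugation we have
\[
\Pi_i=f_if_i^*,\qquad f_i=\tfrac12\big(\gamma_i+\ii(\cos\varphi\,\gamma_i'+\sin\varphi\,\gamma_0)\big).
\]
With $\{\cdot,\cdot\}$ denoting the anticommutator, these operators satisfy
\begin{equation}\label{CAR}
f_i^2=0,\qquad\{f_i,f_i^*\}=1,\qquad\{f_i,f_l\}=-\kappa,\qquad\{f_i,f_l^*\}=\kappa\qquad(i\ne l).
\end{equation}

We may assume that the product is $\Pi_{i_k}\cdots\Pi_{i_1}$. Take a unit vector $v=v_0$ and put
\[
v_t=\Pi_{i_t}v_{t-1},\qquad u_t=v_{t-1}-v_t,\qquad\delta=1-\|v_k\|^2=\sum_t\|u_t\|^2.
\]
Note that $f_{i_t}v_t=0$ and $u_t=f_{i_t}^*f_{i_t}u_t$. It suffices to prove that $\delta\ge\kappa^2j(j-1)/6$, so we may assume that $\delta\le k^2\kappa^2$. Then
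\[
\sum_t\|u_t\|\le\eta:=k^{3/2}\kappa,\qquad\text{where}\quad\kappa\le\eta\le\tfrac1{12},\quad\eta^2\le\tfrac{\kappa}{12}.
\]
Consequently $\|v-v_t\|\le\eta$ for all $t$, and $\|f_iv\|\le\eta$ for every index $i$ in the product.

Let $t$ be the first occurrence of an index $i$. Let $l$ be an index which occurs earlier, and let $t'$ be its last occurrence before $t$. Put $y=f_i^*f_l^*v$. By \eqref{CAR},
\[
\langle y,v_t\rangle=0,\qquad\langle y,v_{t'}\rangle=-\kappa\langle v,v_{t'}\rangle.
\]
If $t'<t''<t$, the index $h=i_{t''}$ differs from $i$ and $l$, and so
\[
f_hy=\kappa f_l^*v-\kappa f_i^*v+f_i^*f_l^*f_hv.
\]
This vector has norm at most $3\eta$, whence $|\langle y,u_{t''}\rangle|\le3\eta\|u_{t''}\|$. Since $v_{t'}-v_t=u_{t'+1}+\dots+u_t$, we obtain
\begin{equation}\label{jump}
|\langle f_l^*v,f_iu_t\rangle|=|\langle y,u_t\rangle|\ge\kappa(1-\eta)-3\eta^2\ge\tfrac23\kappa.
\end{equation}

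Let $F=\sum_l\alpha_lf_l^*$, with the sum over the indices in the product. By \eqref{CAR},
\[
\|F\|^2\le\|\{F,F^*\}\|\le(1+k\kappa)\sum_l|\alpha_l|^2.
\]
By duality, $\sum_l|\langle f_l^*v,f_iu_t\rangle|^2\le\frac{13}{12}\|u_t\|^2$. Now sum over the first occurrences $t$. Each pair of indices contributes once through \eqref{jump}, so $\frac{13}{12}\delta\ge\frac49\kappa^2\binom j2$. This implies the required bound.
\end{proof}

Identify $\ell^2(2^{[N]})$ with $(\C^2)^{\otimes N}$ through indicator functions, and put
\[
\Theta=\Big(\frac{1+\Pi}2\Big)^{\otimes N}.
\]
This operator has norm one. Nevertheless, $B_a^*\Theta B_a$ is far smaller than the number operator.

\begin{lemma}\label{noise}
Suppose that $k^3\kappa\le1/12$ and $N\kappa^2\ge48\alpha>0$. Then, for $n\ge1$,
\[
\|\Theta^{1/2}B_a\|_n^2\le2k\exp\Big(\frac{(\log n+\alpha)^2}{4\alpha k}\Big).
\]
\end{lemma}

\begin{proof}
We have
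\[
B_a^*\Theta B_a=\sum_{I,J\in\I_a}\Theta(J,I)\,\partial_{a,J}^*\partial_{a,I}\otimes\Psi_J\Psi_I.
\]
This involves only the variables $g_{a,I}$ and preserves each of their Wiener chaoses. The asserted bound increases with $n$, so it suffices to treat the $n$-th chaos. We identify it with the symmetric tensors in $\ell^2(\I_a)^{\otimes n}$. There our operator is the restriction of $\sum_{i=1}^nV_i\Theta_iV_i$. Here $\Theta_i$ is the compression of $\Theta$ to $\ell^2(\I_a)$ acting on the $i$-th factor, and $V_i$ is the selfadjoint unitary
\[
V_i(e_{I_1}\otimes\cdots\otimes e_{I_n}\otimes\xi)=e_{I_1}\otimes\cdots\otimes e_{I_n}\otimes\Psi_{I_i}\xi.
\]

Let $V=V_1\cdots V_n$, and let $U_i$ be multiplication by $\prod_{l<i}(-1)^{|I_l\cap I_i|}$. By \eqref{signs}, $V_iV=\pm U_i\prod_{l\ne i}V_l$. Each $V_l$ with $l\ne i$ commutes with $U_i$ and $\Theta_i$. Hence
\[
V^*\Big(\sum_iV_i\Theta_iV_i\Big)V=\sum_iU_i\Theta_iU_i.
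\]
The right side is a compression of the operator given by the same formula on
\[
\ell^2(2^{[N]})^{\otimes n}=\big((\C^2)^{\otimes n}\big)^{\otimes N}.
\]
On this space $U_i$ is a tensor power over the $N$ sites. At each site it fixes $\sigma_i^z$ and conjugates $\sigma_i^x$ to $\sigma_1^z\cdots\sigma_{i-1}^z\sigma_i^x$. So it remains to estimate the positive operator
\[
T=\sum_{i=1}^nt_i^{\otimes N},\qquad t_i=\frac{1+\Pi_i}2.
\]

Consider a product $t_{i_1}\cdots t_{i_k}$ with $j$ different indices. It is the average of the $2^k$ subproducts of $\Pi_{i_1}\cdots\Pi_{i_k}$, and each pair of different indices survives in at least a quarter of them. By Lemma \ref{projections} its norm is at most $1-\kappa^2j(j-1)/48$. Its $N$-th tensor power therefore has norm at most $e^{-\alpha j(j-1)}$. Expanding the $k$-th power as in the Cotlar--Stein lemma, we find
\[
\|T\|^k=\|T^k\|\le\sum_{j=1}^kn^jj^ke^{-\alpha j(j-1)}\le k^{k+1}\exp\Big(\frac{(\log n+\alpha)^2}{4\alpha}\Big).
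\]
Take the $k$-th root and use $k^{1/k}\le2$.
\end{proof}

\subsection{Commutation relations and norm estimate}

Put $\Lambda=\Lambda_N=\exp(2N^{1/20})$.

\begin{proposition}\label{approx}
The norms $\|A_a\|_\Lambda$ and $\|A_a^*\|_\Lambda$ are bounded as $N\to\infty$, and
\[
\|A_aA_b^*-\delta_{ab}-q_{ab}A_b^*A_a\|_\Lambda\to0,\qquad\|\Delta^{ab}_{q_{ab}}B_a\|_\Lambda\to0.
\]
\end{proposition}

\begin{proof}
Fix $a,b$. We first find real numbers $q'=q'_{ab}(N)$ such that
\begin{equation}\label{goal}
|q'|\le e^{-p_ap_b/(2N)},\qquad\|B_b^*\Delta_{q'}B_a\|_\Lambda+\|\Delta_{q'}B_a\|_\Lambda+\|\Delta_{q'}\|\to0.
\end{equation}

Let $\rho_a=p_a/N$, $\pi_a(1)=\rho_a$ and $\pi_a(0)=1-\rho_a$. Let $\theta_a=m_a\rho_a^{p_a}(1-\rho_a)^{N-p_a}$. Stirling's formula gives $\theta_a\ge1/(3\sqrt{p_a})$. Define the $2\times2$ matrix
\[
\k(y,x)=(-1)^{xy}\sqrt{\pi_b(y)\pi_a(x)},\qquad x,y\in\{0,1\}.
\]
Then $\Delta_0$ is the restriction of $(-1)^{p_ap_b}(\theta_a\theta_b)^{-1/2}\,\k^{\otimes N}$ to $\I_b\times\I_a$. The singular values $\mu\ge\nu$ of $\k$ satisfy
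\[
\mu^2+\nu^2=1,\qquad\mu\nu=2\sqrt{\rho_a(1-\rho_a)\rho_b(1-\rho_b)}.
\]
Since $\rho_a,\rho_b\le1/2$, it follows that
\[
\sqrt{\rho_a\rho_b}\le\nu\le3\sqrt{\rho_a\rho_b},\qquad\mu^N\le e^{-p_ap_b/(2N)}.
\]

\medskip
Case I: $p_ap_b\ge N^{11/10}$. Take $q'=0$. Then $\|\Delta_0\|\le3\sqrt N\exp(-N^{1/10}/2)$, while $\|B_a\|_\Lambda^2$ and $\|B_b\|_\Lambda^2$ are at most $\Lambda$. This gives \eqref{goal}.

\medskip
Case II: $p_ap_b<N^{11/10}$. Now $\rho_a$ and $\rho_b$ lie between $N^{-1/2}/C$ and $CN^{-2/5}$. Write the real singular value decomposition
\[
\k=\mu|u'\rangle\langle u|+\nu|v'\rangle\langle v|.
\]
The vector $u$ is the top eigenvector of
\[
\k^*\k=\tfrac12\Big(1+(1-2\rho_a)\sigma^z+2(1-2\rho_b)\sqrt{\rho_a(1-\rho_a)}\,\sigma^x\Big).
\]
Hence $|u\rangle\langle u|$ is a projection of the form $\Pi$ with $\kappa=(2+o(1))\rho_a$. Likewise $|u'\rangle\langle u'|$ has $\kappa=(2+o(1))\rho_b$. Let $\Theta$ and $\Theta'$ be the corresponding tensor powers. Lemma \ref{noise} applies with $k=\lceil N^{1/10}\rceil$ and a fixed $\alpha>0$, and it yields
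\begin{equation}\label{columns}
\|\Theta^{1/2}B_a\|_\Lambda^2+\|\Theta'^{\,1/2}B_b\|_\Lambda^2\le CN^{1/10}.
\end{equation}

We have
\[
\k^{\otimes N}=\mu^N|u'\rangle\langle u|^{\otimes N}+\Theta'^{\,1/2}Y\Theta^{1/2},
\]
where $Y$ is $(\mu|u'\rangle\langle u|+2\nu|v'\rangle\langle v|)^{\otimes N}$ with the term $\mu^N|u'\rangle\langle u|^{\otimes N}$ removed. In particular $\|Y\|\le2\nu$.

The vector $u^{\otimes N}$ is constant on $\I_a$. The squared norm of its restriction is the probability that a binomial variable with $N$ trials equals $p_a$. This probability is largest when the success parameter is $\rho_a$, so it is at most $\theta_a$. The same holds for $u'^{\otimes N}$ on $\I_b$. Thus the first term contributes to $\Delta_0$ a constant kernel $q'/\sqrt{m_am_b}$ with $|q'|\le\mu^N$, and $\Delta_{q'}$ is the restriction of $\pm(\theta_a\theta_b)^{-1/2}\Theta'^{\,1/2}Y\Theta^{1/2}$. By \eqref{columns}, each of the three norms in \eqref{goal} is at most
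\[
C(\theta_a\theta_b)^{-1/2}\,\nu\,N^{1/10}\le C(p_ap_b)^{3/4}N^{-9/10}\le CN^{-3/40}.
\]
This completes the proof of \eqref{goal}.

\medskip
Next we check that $q'\to q_{ab}$. If $\lambda_a\lambda_b=\infty$, this is part of \eqref{goal}. Otherwise, choose $I\in\I_a$ and $J\in\I_b$ independently and uniformly. Then $|I\cap J|$ is asymptotically Poisson with mean $\lambda_a\lambda_b$, so the mean of $\e(I,J)$ tends to $q_{ab}$. This mean differs from $q'$ by at most $\|\Delta_{q'}\|$.

Finally, there is $q_0<1$ with $|q'_{aa}|\le q_0$ for all large $N$. Since $\|A_a\|_n=\|A_a^*\|_{n-1}$, formulas \eqref{defect} and \eqref{goal} give
\[
\|A_a^*\|_n^2\le2+q_0\|A_a^*\|_{n-1}^2,\qquad 1\le n\le\Lambda.
\]
As $\|A_a^*\|_0=1$, these norms are bounded. We may now replace $q'$ by $q_{ab}$ in the first two norms of \eqref{goal}, at a cost of at most $C|q'-q_{ab}|$.
\end{proof}

\section{Gaussian operators as strong limits}\label{sec4}

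\subsection{Moments}

We start with the convergence of moments, in a form which also covers the two-sided case. Let
\[
S_N(x)=\frac1{m_1}\sum_{I\in\I_1}\Psi_Ix\Psi_I,\qquad x\in\M_N.
\]

\begin{lemma}\label{moments}
\begin{enumerate}[\rm(1)]
\item Let $K=K_N\subset[N]$ be deterministic. Let $X$ be obtained from $\Psi_K$ by a fixed finite sequence of operations, each of which is $S_N$ or a left or right multiplication by some $H_a$. Then $\tr(\Psi_KX)-\E\tr(\Psi_KX)\to0$ almost surely.
\item For every polynomial $P$ we have $\tr P(H)\to\tau(P(s))$ almost surely.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Proposition \ref{approx} gives
\[
\E\|H_a\|^{2N}\le\E\Tr H_a^{2N}=\sum_e\langle1\otimes e,(A_a+A_a^*)^{2N}(1\otimes e)\rangle\le2^{N/2}C^{2N},
\]
where $e$ runs over an orthonormal basis. So every fixed moment of $\|H_a\|$ is bounded.

The map $S_N$ is a contraction in operator norm, and $\tr(xS_N(y))=\tr(S_N(x)y)$. Hence $\partial_{a,I}\tr(\Psi_KX)=m_a^{-1/2}\tr(\Psi_Iy_a)$, where $y_a$ does not depend on $I$ and $\|y_a\|$ is bounded by a fixed polynomial in the $\|H_b\|$. The $\Psi_I$ are orthonormal, so the Gaussian Poincar\'e inequality bounds the variance by
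\[
\sum_am_a^{-1}\,\E\|y_a\|^2\le CN^{-2}.
\]
The Borel--Cantelli lemma finishes the proof.

(2) Let the $\Psi_I$ act on $L^2(\M_N,\tr)$ from the left. Then $\E\tr P(H)$ is the expectation of $P(A+A^*)$ in the vector $1\otimes1$, which all $A_a$ annihilate. Move the annihilation operators to the right. By Proposition \ref{approx}, the result differs by $o(1)$ from that of the same computation in $\F$. Now apply (1) with $K=\emptyset$.
\end{proof}

\subsection{Strong convergence}

\begin{theorem}\label{main}
Suppose that $p_a\le N/2$ has constant parity and $p_a/\sqrt N\to\lambda_a\in(0,\infty]$ for each $a\in[d]$. Let $s_1,\dots,s_d$ be the mixed $q$-Gaussian operators with parameters \eqref{Q}.
\begin{enumerate}[\rm(1)]
\item Almost surely, for every polynomial $P$,
\[
\tr P(H_1,\dots,H_d)\to\tau(P(s_1,\dots,s_d)),\qquad\|P(H_1,\dots,H_d)\|\to\|P(s_1,\dots,s_d)\|.
\]
\item Let $P_N$ be nonzero deterministic polynomials of bounded degree, whose coefficients are matrices of size $D_N\le\exp(\exp(N^{1/20}))$. Then, almost surely,
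\[
\frac{\|P_N(H_1,\dots,H_d)\|}{\|P_N(s_1,\dots,s_d)\|}\to1.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $P_N$ be as in (2), of degree at most $n$, and normalize it by $\|P_N(s)\|=1$. The monomials in $s$ are linearly independent, and bounded functionals are completely bounded. Hence the coefficients of $P_N$ are uniformly bounded. For a free ultrafilter $\U$ they define a polynomial $P_\U$ with coefficients in the C$^*$-ultraproduct $\mathcal C=\prod_\U M_{D_N}(\C)$. We claim that
\begin{equation}\label{min}
\|P_\U(s)\|_{\mathcal C\otimes_{\min}\A_Q}=1.
\end{equation}
The inequality $\le$ holds because $\mathcal C$ is a quotient of $\prod_NM_{D_N}(\C)$. The inequality $\ge$ is Proposition \ref{compare}, applied on the Hilbert space ultraproduct of the $\C^{D_N}\otimes\F$.

\medskip
Step 1: The bound on vectors of degree at most $\Lambda/2$. Take $\mathcal H=\C^{D_N}\otimes\C^{2^{N/2}}$. We show that
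\begin{equation}\label{fockbound}
\limsup_{N\to\infty}\|P_N(A+A^*)\|_{\Lambda/2}\le1.
\end{equation}
Consider the bounded sequences $\xi_N\in\mathcal G\otimes\mathcal H$ such that $\xi_N$ has degree at most $\Lambda_N/2+j$ for some $j$ independent of $N$. Let $\K$ be the closure of their classes in the Hilbert space ultraproduct along $\U$. By Proposition \ref{approx}, the $A_a$ and $A_a^*$ induce bounded, mutually adjoint operators on $\K$ which satisfy \eqref{CCR} exactly. They commute with the action of $\mathcal C$. Proposition \ref{compare} and \eqref{min} show that the limit along $\U$ of the norms in \eqref{fockbound} is at most $1$. As $\U$ is arbitrary, \eqref{fockbound} follows.

\medskip
Step 2: The upper bound. Let $\ell=\lceil\Lambda^{3/4}\rceil$, so that $2n\ell\le\Lambda/2$. Apply \eqref{fockbound} to $P_N^*P_N$. Summing over an orthonormal basis of $\mathcal H$, we get
\[
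\E\|P_N(H)\|^{2\ell}\le\sum_e\big\langle1\otimes e,\big((P_N^*P_N)(A+A^*)\big)^\ell(1\otimes e)\big\rangle\le D_N2^{N/2}(1+o(1))^\ell.
\]
Since $\log D_N+N=o(\ell)$, Markov's inequality gives, for each $\e>0$ and all large $N$,
\[
\mathbb P\big(\|P_N(H)\|>1+\e\big)\le\exp(-\exp(N^{1/20})).
\]
Thus $\limsup\|P_N(H)\|\le1$ almost surely.

\medskip
Step 3: Proof of (1). Step 2 and Lemma \ref{moments}(2) hold simultaneously for all polynomials with coefficients in $\mathbb Q+\ii\mathbb Q$, and then for all polynomials by approximation. Convergence of moments and the faithfulness of $\tau$ give $\liminf\|P(H)\|\ge\|P(s)\|$. This proves (1).

\medskip
Step 4: The lower bound in (2). Fix a sample for which (1) holds. The C$^*$-ultraproduct of the algebras $M_{D_N}(\C)\otimes\M_N$ then contains commuting copies of $\mathcal C$ and $\A_Q$. The product map is injective on their algebraic tensor product. Indeed, suppose that $\sum_iz_ix_i=0$, where $z_i\in\mathcal C$ and the $x_i\in\A_Q$ are orthonormal for $\tau$. Multiplying by $x_j^*$ and applying $\mathrm{id}\otimes\tr$ gives $z_j=0$.

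So the ultraproduct induces a C$^*$-norm on the algebraic tensor product. By Takesaki's theorem it dominates the minimal norm. Hence \eqref{min} gives $\lim_\U\|P_N(H)\|\ge1$ for every $\U$.
\end{proof}

By functional calculus, the spectrum of a selfadjoint polynomial in the $H_a$ converges almost surely, in Hausdorff distance, to the spectrum of the same polynomial in the $s_a$. We also recover, for all $q$, two consequences obtained in \cite{CC26} for $|q|<\sqrt2-1$. The deduction is the one used there.

\begin{corollary}
For every $q\in(-1,1)$ the algebra $\A_q$ is MF. If $d\ge2$, then $\operatorname{Ext}(\A_q)$ is not a group.
\end{corollary}

\begin{proof}
A sample satisfying Theorem \ref{main}(1) embeds $\A_q$ into $\prod_N\M_N/\bigoplus_N\M_N$, which is the MF property. Let $d\ge2$. The algebra $\A_q$ is exact \cite{KN11}, its only tracial state is $\tau$ \cite{AJW26}, and the von Neumann algebra it generates is not injective \cite{Nou04}. An amenable trace on an exact algebra generates an injective von Neumann algebra \cite{Bro06}. So $\A_q$ has no amenable trace, and it is not quasidiagonal. For a separable MF algebra which is not quasidiagonal, Ext is not a group \cite{Bro04}.
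\end{proof}

\subsection{Left and right multiplication}

For $x\in\M_N$, let $x^L$ and $x^R$ denote left and right multiplication by $x$ on $L^2(\M_N,\tr)$.

\begin{theorem}\label{twosided}
Suppose that all $p_a$ equal $p$, that $p$ has constant parity, and that $p/\sqrt N\to\lambda\in(0,\infty)$. Put $q=(-1)^pe^{-2\lambda^2}$. Let $\Sigma=[0,1]$ if $p$ is even and $\Sigma=[-1,1]$ if $p$ is odd. Then, almost surely, for every polynomial $P$ in $2d+1$ variables,
\[
\lim_{N\to\infty}\|P(H^L,H^R,S_N)\|=\sup_{t\in\Sigma}\|P(x^{(t)},y^{(t)},S^{(t)})\|.
\]
\end{theorem}

\begin{proof}
As before, it suffices to treat one polynomial at a time. Write $m=\binom Np$.

\medskip
Step 1: The spectrum of $S_N$ converges to $\Sigma$. We have $S_N\Psi_K=\chi(K)\Psi_K$, where $\chi(K)$ is the mean of $\e(I,K)$ over $I\in\I_1$. Since $\chi(K^c)=(-1)^p\chi(K)$, it suffices to show that
\[
\chi(K)-(-1)^{p|K|}e^{-2p|K|/N}\to0\qquad\text{uniformly for }|K|\le N/2.
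\]
Along a subsequence on which $p|K|/N$ has a finite limit, this follows from the Poisson limit of $|I\cap K|$.

Suppose instead that $p|K|/N\to\infty$, so that $|K|\ge4p$ eventually. Choose $p$ disjoint pairs of points of $[N]$ at random, and form $I$ by tossing a coin in each pair. If some pair has exactly one point in $K$, the conditional mean of $\e(I,K)$ is zero. Given the previous pairs, each new pair has this property with probability at least
\[
2(|K|-2p)(N-|K|-2p)/N^2\ge|K|/(4N).
\]
Hence $|\chi(K)|\le e^{-p|K|/(4N)}\to0$.

\medskip
Step 2: The upper bound. Take $\mathcal H=L^2(\M_N,\tr)$. Both families $(\Psi_I^L)$ and $(\Psi_I^R)$ satisfy \eqref{signs}. Let $l_a$ and $r_a$ be the corresponding operators $A_a$, and let $S=1\otimes S_N$. The two relations in the middle column of \eqref{chord} hold exactly. By Proposition \ref{approx}, those in the first column hold up to an error which tends to zero in $\|\cdot\|_\Lambda$.

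For the last column, put $U_J=\Psi_J^L\Psi_J^R$. Then $S_N=m^{-1}\sum_JU_J$ and $b_{a,I}U_J=\e(I,J)U_Jb_{a,I}$. Therefore
\[
(l_aS-qSl_a)\xi=m^{-1/2}\sum_JU_J\sum_I\Delta_q(J,I)\,b_{a,I}\xi.
\]
By the Cauchy--Schwarz inequality, the norm of this vector is at most $\|\Delta_qB_a\xi\|$. So $\|l_aS-qSl_a\|_\Lambda\to0$ by Proposition \ref{approx}, and the same holds for $r_a$.

On the space $\K$ constructed in Step 1 of the proof of Theorem \ref{main}, all the relations \eqref{chord} hold exactly, and $S$ has spectrum in $\Sigma$. Steps 1 and 2 of that proof now apply, with Proposition \ref{compare2} in place of Proposition \ref{compare} and with $\dim\mathcal H=2^N$. They give the upper bound.

\medskip
Step 3: The lower bound. Fix $t\in\Sigma$ and choose $K=K_N$ with $\chi(K)\to t$. The vector $1\otimes\Psi_K$ is annihilated by all $l_a$ and $r_a$, and it is an eigenvector of $S$. The approximate relations, the reordering which led to \eqref{vac}, and Lemma \ref{moments}(1) show that
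\[
\langle\Psi_K,P'(H^L,H^R,S_N)\Psi_K\rangle\to\langle\Omega_t,P'(x^{(t)},y^{(t)},S^{(t)})\Omega_t\rangle
\]
almost surely, for every polynomial $P'$. Since $\Omega_t$ is cyclic, we get
\[
\liminf\|P(H^L,H^R,S_N)\|\ge\|P(x^{(t)},y^{(t)},S^{(t)})\|.
\]
Apply this to a sequence of values of $t$ along which the supremum is approached.
\end{proof}

\begin{example}
Let $d=1$, let $p$ be even and let $\mu\ge0$. For two copies of one SYK matrix coupled through $S_N$, an outlier appears at $\mu_0=2/\sqrt{1-q}$:
\[
\lim_{N\to\infty}\|H^L+H^R+\mu S_N\|=\begin{cases}2\mu_0,&\mu\le\mu_0,\\ \mu+\mu_0^2/\mu,&\mu>\mu_0.\end{cases}
\]
Indeed, by \eqref{chord} the moments of $x^{(t)}+y^{(t)}+\mu S^{(t)}$ in any word vector are polynomials in $t$ with nonnegative coefficients. So the supremum in Theorem \ref{twosided} is attained at $t=1$. There $S=1-(1-q)c^*c$, and for $\mu>0$ the operator is
\[
2(c+c^*)+\mu S=\mu+\frac{\mu_0^2}\mu-\mu(1-q)(c-z)^*(c-z),\qquad z=\frac2{\mu(1-q)}.
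\]
It is bounded below by $-2\mu_0$. If $\mu>\mu_0$, then $z<(1-q)^{-1/2}$ is an eigenvalue of $c$, which gives the second line. The first line follows by monotonicity in $\mu$, since the top of the spectrum is $2\mu_0$ at $\mu=0$ and at most $2\mu_0$ at $\mu=\mu_0$.
\end{example}

\subsection{Gaussian operators of type D}

Let $q\in(-1,1)$, and let $x\mapsto\overline x$ be a selfadjoint linear involution of $\C^d$. The Fock space of type D \cite{BEH17} is $\bigoplus_n(\C^d)^{\otimes n}$ with the inner product given by the symmetrizers of the Coxeter groups $D(n)$, which are strictly positive. Its creation operators $d_q^*(e_a)$ attach a letter on the left. By \cite[Theorem 3.4]{BEH17}, their adjoints are
\begin{equation}\label{typeD}
d_q(e_a)=c_a+q^{n-1}J\,r_q(\overline e_a)\qquad\text{on }(\C^d)^{\otimes n}.
\end{equation}
Here $c_a$ and $r_q$ are the left and right annihilation operators of the $q$-Fock space $\F$. The operator $J$ applies the involution to the last tensor factor, and $J\Omega=0$. Put $G_a=d_q(e_a)+d_q^*(e_a)$.

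\begin{lemma}\label{compact}
There is a unitary $U$ from the completed Fock space of type D onto $\F$ such that $U\Omega=\Omega$ and each $UG_aU^*-s_a$ is compact.
\end{lemma}

\begin{proof}
Write \eqref{typeD} as $d_q(e_a)=c_a+k_a$. By (F2) and (F3), $J$ is bounded on $\F$. So $k_a$ has norm at most $C|q|^{n-1}$ on $\F_n$, and it is compact. The inner product of type D on $\F_n$ is $\langle\cdot,Z_n\cdot\rangle$ for a positive invertible operator $Z_n$. The definition of the adjoint gives
\[
c_aZ_n=Z_{n-1}(c_a+k_a),\qquad Z_{n-1}^{-1}c_a=(c_a+k_a)Z_n^{-1}.
\]
Multiply both identities by $c_a^*$ on the left and sum over $a$. Test the first on a top eigenvector of $Z_n$ and the second on a top eigenvector of $Z_n^{-1}$. Since $M\ge\omega$, we obtain
\[
\|Z_n\|\le(1+C|q|^{n-1})\|Z_{n-1}\|,\qquad(1-C|q|^{n-1})\|Z_n^{-1}\|\le\|Z_{n-1}^{-1}\|.
\]
Hence $Z=\bigoplus_nZ_n$ is bounded and invertible on $\F$. The commutator $c_aZ-Zc_a=Zk_a$ is compact, so $Z^{1/2}$ also commutes with $c_a$ and $c_a^*$ modulo compact operators. Take $U=Z^{1/2}$.
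\end{proof}

\begin{theorem}
Let $H_1,\dots,H_d$ be SYK matrices of a common order corresponding to $q$, and let $v_N$ be an independent, uniformly distributed unit vector. There are selfadjoint random matrices $G_a^{(N)}$ such that, almost surely, for every polynomial $P$,
\[
\langle v_N,P(G^{(N)})v_N\rangle\to\langle\Omega,P(G)\Omega\rangle,\qquad\|P(G^{(N)})\|\to\|P(G)\|.
\]
The rank of $G_a^{(N)}-H_a$ can be made to grow arbitrarily slowly.
\end{theorem}

\begin{proof}
Given $H$, the variable $\langle v_N,P(H)v_N\rangle$ has mean $\tr P(H)$ and variance at most $2^{-N/2}\|P(H)\|^2$. So it converges almost surely to $\tau(P(s))$. Fix a sample for which this and Theorem \ref{main}(1) hold for all $P$.

Let $\mathcal B\subset\prod_\U\M_N$ be generated by the $H_a$ and the projection $e=(v_Nv_N^*)$. Then $\mathcal B=\A_q+\mathcal J$, where $\mathcal J$ is the closed ideal generated by $e$, and $exe=\tau(x)e$ for $x\in\A_q$. The GNS representation $\pi$ of the limiting vector state acts on $\F$. It is the identity on $\A_q$ and sends $e$ to the vacuum projection $E$. Since $e\mathcal Be=\C e$, it maps $\mathcal J$ faithfully onto the compact operators. The algebra $\A_q$ contains no nonzero compact operator, because it generates a diffuse von Neumann algebra. Thus $\pi$ is faithful. As $\U$ is arbitrary, the norms and vector states of all polynomials in $(H,v_Nv_N^*)$ converge to those of the same polynomials in $(s,E)$.

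By Lemma \ref{compact} and the cyclicity of $\Omega$, the operator $UG_aU^*-s_a$ is a norm limit of selfadjoint polynomials $\Phi_{a,n}(s,E)$ in which every monomial contains $E$. Put
\[
G_a^{(N)}=H_a+\Phi_{a,n(N)}(H,v_Nv_N^*).
\]
To choose $n(N)$, enumerate the polynomials with coefficients in $\mathbb Q+\ii\mathbb Q$. For each $n$ take $N_n$ so that, with probability at least $1-2^{-n}$, the following holds for all $N\ge N_n$: the norms and vector states of the first $n$ polynomials in the matrices $H_a+\Phi_{a,n}(H,v_Nv_N^*)$ are within $1/n$ of their limits. By the Borel--Cantelli lemma, any sequence $n(N)\to\infty$ with $N\ge N_{n(N)}$ has the required properties. The rank of the perturbation is at most the number of monomials in $\Phi_{a,n(N)}$.
\end{proof}

\begin{center}
Open problems
\end{center}

\begin{enumerate}[\rm(1)]
\item Determine the largest size of the coefficients allowed in Theorem \ref{main}(2). The exponent $1/20$ was not optimized.
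\item Find the strong limit of independent SYK matrices of odd order $1\ll p\ll\sqrt N$, where $q\to-1$.
\item Extend Theorem \ref{twosided} to mixed orders and to coefficients of growing size.
\item Find a matrix model of type D which is given by a closed formula in the fermions.
\end{enumerate}

\begin{thebibliography}{99}
\small
\bibitem{AJW26} T. Amrutam, D. Jekel and M. Wasilewski, Simplicity of $q$-Gaussian C$^*$-algebras, arXiv:2606.10723.
\bibitem{BKNPW26} A. S. Bandeira, D. Kunisky, P. Nizi\'c-Nikolac, L. Pesenti and R. Wang, Matrix concentration and equivalent operators on Fock spaces, arXiv:2610.01982.
\bibitem{BKM26} A. Basu, P. K. Kothari and S. Midha, Sharp bounds on ground state energy of the SYK model, arXiv:2607.27185.
\bibitem{BINT19} M. Berkooz, M. Isachenkov, V. Narovlansky and G. Torrents, Towards a full solution of the large $N$ double-scaled SYK model, J. High Energy Phys. 03 (2019), 079.
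\bibitem{B98} M. Bo\.zejko, Completely positive maps on Coxeter groups and the ultracontractivity of the $q$-Ornstein--Uhlenbeck semigroup, Banach Center Publ. 43 (1998), 87--93.
\bibitem{B99} M. Bo\.zejko, Ultracontractivity and strong Sobolev inequality for $q$-Ornstein--Uhlenbeck semigroup $(-1<q<1)$, Infin. Dimens. Anal. Quantum Probab. Relat. Top. 2 (1999), 203--220.
\bibitem{BEH15} M. Bo\.zejko, W. Ejsmont and T. Hasebe, Fock space associated to Coxeter groups of type B, J. Funct. Anal. 269 (2015), 1769--1795.
\bibitem{BEH17} M. Bo\.zejko, W. Ejsmont and T. Hasebe, Noncommutative probability of type D, Internat. J. Math. 28 (2017), 1750010.
\bibitem{BS91} M. Bo\.zejko and R. Speicher, An example of a generalized Brownian motion, Comm. Math. Phys. 137 (1991), 519--531.
\bibitem{BS94} M. Bo\.zejko and R. Speicher, Completely positive maps on Coxeter groups, deformed commutation relations, and operator spaces, Math. Ann. 300 (1994), 97--120.
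\bibitem{Bra14} M. Brannan, Strong asymptotic freeness for free orthogonal quantum groups, Canad. Math. Bull. 57 (2014), 708--720.
\bibitem{Bro04} N. P. Brown, On quasidiagonal C$^*$-algebras, Adv. Stud. Pure Math. 38 (2004), 19--64.
\bibitem{Bro06} N. P. Brown, Invariant means and finite representation theory of C$^*$-algebras, Mem. Amer. Math. Soc. 184 (2006), no. 865.
\bibitem{CC26} M. Caspers and E. Chen, Strongly convergent matrix models for $q$-Gaussian algebras, arXiv:2607.15100.
\bibitem{ES14} L. Erd\H os and D. Schr\"oder, Phase transition in the density of states of quantum spin glasses, Math. Phys. Anal. Geom. 17 (2014), 441--464.
\bibitem{FTW19} R. Feng, G. Tian and D. Wei, Spectrum of SYK model, Peking Math. J. 2 (2019), 41--70.
\bibitem{HT05} U. Haagerup and S. Thorbj\o rnsen, A new application of random matrices: $\operatorname{Ext}(C^*_{\rm red}(F_2))$ is not a group, Ann. of Math. 162 (2005), 711--775.
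\bibitem{He26} Y. He, Free energy and spectral edge of the SYK model, arXiv:2607.18998.
\bibitem{JSW94} P. E. T. J\o rgensen, L. M. Schmitt and R. F. Werner, $q$-canonical commutation relations and stability of the Cuntz algebra, Pacific J. Math. 165 (1994), 131--151.
\bibitem{KN11} M. Kennedy and A. Nica, Exactness of the Fock space representation of the $q$-commutation relations, Comm. Math. Phys. 308 (2011), 115--132.
\bibitem{LS23} H. W. Lin and D. Stanford, A symmetry algebra in double-scaled SYK, SciPost Phys. 15 (2023), 234.
\bibitem{Mi23} A. Miyagawa, A short note on strong convergence of $q$-Gaussians, Internat. J. Math. 34 (2023).
\bibitem{Nou04} A. Nou, Non injectivity of the $q$-deformed von Neumann algebra, Math. Ann. 330 (2004), 17--38.
\bibitem{PS22} M. Pluma and R. Speicher, A dynamical version of the SYK model and the $q$-Brownian motion, Random Matrices Theory Appl. 11 (2022).
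\bibitem{Sn01} P. \'Sniady, Gaussian random matrix models for $q$-deformed Gaussian variables, Comm. Math. Phys. 216 (2001), 515--537.
\bibitem{Sp92} R. Speicher, A non-commutative central limit theorem, Math. Z. 209 (1992), 55--66.
\bibitem{V91} D. Voiculescu, Limit laws for random matrices and free products, Invent. Math. 104 (1991), 201--220.
\end{thebibliography}

\end{document}
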